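# Nonmeasurable subgroups of compact groups: a short proof, and the remaining case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hernández, Hofmann and Morris proved that a compact group whose subgroups are all Haar measurable is a strongly complete metrizable profinite group. We prove this in about a page, using only the Steinhaus–Weil and Peter–Weyl theorems from the theory of compact groups. A second elementary argument removes the exceptional class: in ZFC, every infinite compact group has a nonmeasurable subgroup.

## 1. Introduction

Compact groups are Hausdorff, and *measurable* refers to the completed Haar probability measure $\mu$. "Countable" includes "finite", and $\mathfrak c=2^{\aleph_0}$.

Saeki and Stromberg [10] asked whether every infinite compact group has a nonmeasurable subgroup. The abelian case is in Hewitt and Ross [4, 16.13(d)]. The best general result has been the following.

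**Theorem A** (Hernández, Hofmann and Morris [3]). *Let $G$ be a compact group in which every subgroup is measurable. Then $G$ is profinite and metrizable, and it is strongly complete: every subgroup of finite index is open. Moreover, the commutator subgroup $G'$ has finite index.*

They also proved that every infinite compact group has a non-Borel subgroup.

For non-profinite groups, the proof in [3] uses the structure theory of compact Lie groups, the abstract simplicity of the centre-free simple ones, and Kallman's embedding of matrix groups in $\mathrm{Sym}(\mathbb N)$ [5]. For nonmetrizable profinite groups, a case going back to Peterson [8], it uses a theorem of Smith and Wilson [11]. The non-Borel statement also uses Zelmanov's theorem on infinite abelian subgroups [13]. The later papers [1, 7, 9] quote Theorem A, and I know of no simpler proof in the literature.

For arbitrary infinite metrizable profinite groups, nonmeasurable subgroups were known to exist under additional axioms. Brian and Mislove [1] assume that some non-null set has cardinality less than $\mathfrak c$. Przeździecki, Szewczak and Tsaban [9] assume a cardinal inequality that follows from the Continuum Hypothesis. Paolini and Shelah [7] showed that this inequality is not provable in ZFC.

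**What is new.** Section 2 is a complete proof of Theorem A that uses no Lie theory and none of [5, 8, 11, 13]. Both of its main steps rest on one observation: if all subgroups are measurable, the group is not an increasing union of a sequence of proper subgroups.

Section 3, which is not needed for Theorem A, answers the question of Saeki and Stromberg without additional axioms. To my knowledge this result is new.

**Theorem B.** *Every infinite compact group has a nonmeasurable subgroup. In particular, it has a non-Borel subgroup.*

Section 4 recovers two auxiliary results of [3] that our proofs bypass.

**Sources of ideas.** Filtering a field by a transcendence basis and taking pointwise limits of homomorphisms into a finite group are standard devices. The recursion in Section 3 follows the plan of [9]: omit one element, and control all words by Fubini's theorem. The new point is to require a polynomial rate of decay, which lets the recursion run for $\mathfrak c$ steps in ZFC. The use of a Cantor set that meets each obstacle in finitely many points comes from work of Gruenhage and of Darji and Keleti on covering the line by translates; see [2].

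## 2. Proof of Theorem A

We use two classical facts about a compact group $G$.

* **Steinhaus–Weil** [4, 20.17]. A measurable subgroup of positive measure is open.
* **Peter–Weyl** [4, §22]. The continuous homomorphisms $G\to \mathrm{GL}_d(\mathbb C)$, $d\ge1$, separate the points of $G$.

Throughout this section, assume that every subgroup of $G$ is measurable.

**Lemma 1.**

(a) *Every subgroup of countable index is open, hence closed and of finite index.*

(b) *$G$ is not the union of an increasing sequence of proper subgroups.*

*Proof.* Countably many null sets cannot cover $G$. So a subgroup of countable index has positive measure and is open. Likewise, if $H_1\le H_2\le\cdots$ cover $G$, then $H_n$ has positive measure, and so is open, for all large $n$. By compactness some $H_n$ equals $G$. ∎

**Step 1. Every homomorphism $\rho\colon G\to\mathrm{GL}_d(\mathbb C)$ has finite image.**

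By (a), applied to $\ker\rho$, it suffices to show that the image is countable. Suppose it is not. Then the set $X$ of entries of matrices in $\rho(G)$ is uncountable. Let $T$ be a maximal subset of $X$ that is algebraically independent over $\mathbb Q$. Since $X$ is algebraic over $\mathbb Q(T)$, the set $T$ is infinite.

Choose distinct $t_1,t_2,\ldots\in T$, and let $E_n$ be the field of complex numbers algebraic over $\mathbb Q(T\setminus\{t_n,t_{n+1},\ldots\})$. The subgroups
$$\rho^{-1}\bigl(\mathrm{GL}_d(E_n)\bigr)$$
increase with $n$. They are proper, because the entry $t_n$ is not in $E_n$. They cover $G$, because the entries of each $\rho(x)$ are algebraic over finitely many elements of $T$. This contradicts (b).

**Step 2. There are only finitely many continuous homomorphisms from $G$ to a given finite group $F$.**

Suppose $f_1,f_2,\ldots$ are distinct ones, and let $N=\bigcap_i\ker f_i$. The compact group $G/N$ embeds in $F^{\mathbb N}$, so it is separable. Choose a countable $D\subseteq G$ with $DN$ dense in $G$. Passing to a diagonal subsequence, we may assume that the sequence $f_i(x)$ is eventually constant for each $x\in D$, and hence for each $x\in DN$.

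The subgroups
$$\{x\in G: f_n(x)=f_{n+1}(x)=f_{n+2}(x)=\cdots\}$$
are proper and increase with $n$. By (b), some $a\in G$ lies in none of them. Thus $f_i(a)$ takes two different values infinitely often. Take cluster points $f$ and $g$ of the two corresponding subsequences in the compact product space $F^G$. Then $f$ and $g$ are homomorphisms, they agree on $DN$, and $f(a)\ne g(a)$.

The subgroup $\{x:f(x)=g(x)\}$ is therefore dense and proper. But it contains $\ker f\cap\ker g$, so it has finite index and is closed by (a). This is a contradiction.

**Conclusion.** By Peter–Weyl and Step 1, the continuous homomorphisms from $G$ to the finite symmetric groups separate points. By Step 2 there are countably many of them. So $G$ embeds as a closed subgroup of a countable product of finite groups, and is profinite and metrizable. Strong completeness is part of (a).

Finally, suppose $G/G'$ is infinite. Embed a countably infinite subgroup of it in a countable divisible abelian group. By divisibility, the embedding extends to a homomorphism on $G/G'$. Thus $G$ has a countably infinite quotient, contrary to (a). This proves Theorem A. ∎

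## 3. Proof of Theorem B

By Theorem A, we may assume that $G$ is an infinite metrizable profinite group. We prove the following.

**Proposition.** *Some proper subgroup $H$ of $G$ meets every compact set of positive measure.*

Such an $H$ is nonmeasurable. Otherwise inner regularity would give $\mu(G\setminus H)=0$, and two disjoint cosets of $H$ would both have measure $1$.

Fix open normal subgroups $G=N_0>N_1>\cdots$ forming a neighbourhood base at the identity, and put $q_n=[G:N_n]$. Passing to a subsequence, we may assume that
$$2^nq_{n-1}\le q_n^{1/n}\qquad(n\ge1).\tag{1}$$
In particular $q_n\ge 2^n$.

### 3.1. A covering lemma

Call a sequence $\mathcal A=(\mathcal A_n)_{n\ge1}$ of families of subsets of $G$ *sparse* if there is an integer $k\ge1$ such that, for every $n$:

* $|\mathcal A_n|\le q_n^k$;
* each $A\in\mathcal A_n$ is a union of cosets of $N_n$, and $\mu(A)\le q_n^{-1/k}$.

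Call $Z\subseteq G$ *small for $\mathcal A$* if there are an infinite set $I$ of indices and sets $A_n\in\mathcal A_n$, for $n\in I$, such that each point of $Z$ lies in $A_n$ for all but finitely many $n\in I$.

**Lemma 2.** *Fix countably many sparse sequences. A compact set $K$ of positive measure cannot be covered by fewer than $\mathfrak c$ sets, each small for one of these sequences.*

*Proof.* We build a random binary tree in $G$. For each nonempty finite binary string $s$, independently choose $g_s\in N_{|s|-1}$ according to the Haar probability measure of that subgroup. For $|s|=n$ put
$$x_s=g_{s|1}\,g_{s|2}\cdots g_{s|n},$$
where $s|i$ is the initial segment of length $i$. For $t\in\{0,1\}^{\mathbb N}$, the limit $x_t=\lim_n x_{t|n}$ exists and lies in $x_{t|n}N_n$ for every $n$. It depends continuously on $t$ and the $g_s$ jointly.

Let $\mathcal A$ be one of the given sequences, with constant $k$, and put $m=k(k+2)$. Condition on all $g_s$ with $|s|<n$. The $2^n$ points $x_s$ with $|s|=n$ are then independent, and each is uniformly distributed on a coset of $N_{n-1}$. Each lies in a given $A\in\mathcal A_n$ with probability at most $q_{n-1}q_n^{-1/k}$. By (1), the probability that some $A\in\mathcal A_n$ contains $x_s$ for $m$ distinct strings $s$ of length $n$ is at most
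$$q_n^k\bigl(2^nq_{n-1}q_n^{-1/k}\bigr)^m\le q_n^{\,k+m/n-m/k}=q_n^{\,m/n-2}.$$
For $n\ge m$ this is at most $2^{-n}$. By Borel–Cantelli, almost surely the event occurs for only finitely many $n$.

For such an outcome, every $Z$ that is small for $\mathcal A$ contains $x_t$ for fewer than $m$ values of $t$. Indeed, $m$ distinct such $t$ would have distinct initial segments $t|n$, all with $x_{t|n}\in A_n$, for every large $n\in I$. Almost surely this conclusion holds for all the given sequences at once.

For fixed $t$, the point $x_t$ has distribution $\mu$, since its first factor has distribution $\mu$ and is independent of the others. By Fubini's theorem, the closed set
$$Y=\{t\in\{0,1\}^{\mathbb N}:x_t\in K\}$$
has expected coin-tossing measure $\mu(K)>0$. So we can fix an outcome for which the preceding conclusion holds and $Y$ has positive measure.

Being closed and uncountable, $Y$ has cardinality $\mathfrak c$. A cover of $K$ as in the statement would cover $Y$ by fewer than $\mathfrak c$ finite sets, which is impossible. ∎

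### 3.2. Proof of the Proposition

We keep one element $b\in G$, chosen below, out of the subgroup. Let $w$ be a group word in $d$ variables, not all of which need occur. For $0\le r\le d$ and $\mathbf h\in G^r$, put
$$p_n(w,\mathbf h)=\mu^{d-r}\{\mathbf y\in G^{d-r}: w(\mathbf h,\mathbf y)\in bN_n\}.$$
Here $G^0$ is a one-point probability space. Since $N_n$ is normal, $p_n(w,\mathbf h)$ depends on $\mathbf h$ only through its image in $(G/N_n)^r$.

Call $S\subseteq G$ *good* if, for all such $w$ and $r$ and all $\mathbf h\in S^r$,
$$\text{there is }\varepsilon>0\text{ such that }\ p_n(w,\mathbf h)\le q_n^{-\varepsilon}\ \text{ for infinitely many }n.\tag{2}$$

The union of a nonempty chain of good sets is good. Also, if $S$ is good then $b\notin\langle S\rangle$, since an equation $b=w(\mathbf h)$ with $r=d$ would give $p_n(w,\mathbf h)=1$ for all $n$.

**Choice of $b$.** For $r=0$, the average of $p_n(w,\varnothing)$ over $b\in G$ is $1/q_n$. By Markov's inequality, the set of $b$ with $p_n(w,\varnothing)>q_n^{-1/2}$ has measure at most $q_n^{-1/2}$. These bounds are summable, and there are countably many words. By Borel–Cantelli, the empty set is good for almost every $b$. Fix such a $b$.

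**Claim.** *If $S$ is good, $|S|<\mathfrak c$, and $K$ is compact of positive measure, then $S\cup\{x\}$ is good for some $x\in K$.*

*Proof.* For a word $w$ in $d$ variables, integers $0\le r<d$ and $j\ge1$, and $\mathbf h\in G^r$, put
$$A_n(w,j,\mathbf h)=\{x\in G: p_n(w,(\mathbf h,x))>q_n^{-1/j}\}.$$
This is a union of cosets of $N_n$. As $\mathbf h$ ranges over $G^r$, at most $q_n^r$ different sets arise. Let $\mathcal A_n^{w,r,j}$ consist of those that have measure at most $q_n^{-1/j}$. This defines countably many sequences $\mathcal A^{w,r,j}$, each sparse with $k=\max(r,j)$.

For $\mathbf h\in S^r$, let $Z(w,\mathbf h)$ be the set of $x$ for which (2) fails for $w$ and the tuple $(\mathbf h,x)$. We show that this set is small for one of our sequences. By Fubini's theorem and the goodness of $S$, there are $j\geq 1$ and an infinite set $I$ such that
$$\int_G p_n(w,(\mathbf h,x))\,d\mu(x)=p_n(w,\mathbf h)\le q_n^{-2/j}\qquad(n\in I).$$
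By Markov's inequality, $A_n(w,j,\mathbf h)\in\mathcal A_n^{w,r,j}$ for $n\in I$. If $x\in Z(w,\mathbf h)$, the failure of (2) with $\varepsilon=1/j$ puts $x$ in $A_n(w,j,\mathbf h)$ for all large $n$. So $Z(w,\mathbf h)$ is small for $\mathcal A^{w,r,j}$.

There are at most $\max(|S|,\aleph_0)<\mathfrak c$ sets $Z(w,\mathbf h)$. By Lemma 2, some $x\in K$ lies outside all of them. Any instance of (2) for $S\cup\{x\}$ that involves $x$ can be rewritten, by permuting and identifying variables, with a tuple $(\mathbf h,x)$ where $\mathbf h$ has entries in $S$. Hence $S\cup\{x\}$ is good. ∎

Since $G$ is second countable, we can list its compact sets of positive measure as $(K_\alpha)_{\alpha<\mathfrak c}$. Choose $a_\alpha\in K_\alpha$ recursively so that $\{a_\beta:\beta\le\alpha\}$ is good. The Claim applies at each stage, because $\{a_\beta:\beta<\alpha\}$ is good and has cardinality less than $\mathfrak c$.

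The set of all the $a_\alpha$ is good. So the subgroup $H$ that it generates omits $b$, and it meets every $K_\alpha$. This proves the Proposition and Theorem B. ∎

## 4. Two auxiliary results of Hernández, Hofmann and Morris

Neither result is used above. We include short proofs for completeness.

**A compact group $G$ that is not profinite has a subgroup of countably infinite index** [3, Theorem 2.3].

We use valuations, an idea found in [5, 12]. By Peter–Weyl, some $\rho\colon G\to\mathrm{GL}_d(\mathbb C)$ has infinite image. If the image is countable, take the kernel. Otherwise choose algebraically independent entries $t_1,t_2,\ldots$ as in Step 1.

The fields $\mathbb C$ and $L=\overline{\mathbb Q}_p$ are algebraically closed of transcendence degree $\mathfrak c$ over $\mathbb Q$. Rescale a sequence in a transcendence basis of $L$ by powers of $p$, and then match transcendence bases. This identifies $\mathbb C$ with $L$ in such a way that $|t_n|_p\to\infty$.

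Let $\mathcal O$ be the valuation ring of $L$. The subgroup $U=\mathrm{GL}_d(\mathcal O)$ is open in the separable group $\mathrm{GL}_d(L)$, so it has countable index. Each coset of $U$ has $p$-adically bounded entries, whereas $\rho(G)$ does not. Hence $\rho^{-1}(U)$ has countably infinite index. ∎

**An infinite compact metrizable group $G$ has $2^{\mathfrak c}$ subgroups** [3, Theorem 4.5].

This is a standard application of the Kuratowski–Mycielski theorem [6, 19.1]. That theorem says that, given countably many meagre subsets of finite powers of a nonempty perfect Polish space, there is a Cantor set $P$ such that no tuple of distinct points of $P$ lies in any of them.

Since $G$ has no isolated points, the graph of each word map $G^r\to G$ is closed and nowhere dense. Applying the theorem to these graphs gives a Cantor set $P\subseteq G$ in which no point belongs to the subgroup generated by the others. The $2^{\mathfrak c}$ subsets of $P$ generate distinct subgroups, and $|G|=\mathfrak c$ gives the upper bound. ∎

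Such a group has only $\mathfrak c$ Borel subsets. So this count and Theorem A also give the non-Borel statement without Section 3.

## References

1. W. R. Brian and M. W. Mislove, *Every infinite compact group can have a non-measurable subgroup*, Topology Appl. 210 (2016), 144–146.
2. U. B. Darji and T. Keleti, *Covering $\mathbb R$ with translates of a compact set*, Proc. Amer. Math. Soc. 131 (2003), 2593–2596.
3. S. Hernández, K. H. Hofmann and S. A. Morris, *Nonmeasurable subgroups of compact groups*, J. Group Theory 19 (2016), 179–189. Theorem numbers refer to the June 2014 version, arXiv:1406.6837.
4. E. Hewitt and K. A. Ross, *Abstract Harmonic Analysis I*, Springer, 1963.
5. R. R. Kallman, *Every reasonably sized matrix group is a subgroup of $S_\infty$*, Fund. Math. 164 (2000), 35–40.
6. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
7. G. Paolini and S. Shelah, *On a cardinal invariant related to the Haar measure problem*, arXiv:1809.10442.
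8. H. L. Peterson, *Discontinuous characters and subgroups of finite index*, Pacific J. Math. 44 (1973), 683–691.
9. A. J. Przeździecki, P. Szewczak and B. Tsaban, *The Haar measure problem*, Proc. Amer. Math. Soc. 147 (2019), 1051–1057.
10. S. Saeki and K. Stromberg, *Measurable subgroups and nonmeasurable characters*, Math. Scand. 57 (1985), 359–374.
11. M. G. Smith and J. S. Wilson, *On subgroups of finite index in compact Hausdorff groups*, Arch. Math. 80 (2003), 123–129.
12. S. Thomas, *Infinite products of finite simple groups II*, J. Group Theory 2 (1999), 401–434.
13. E. I. Zelmanov, *On periodic compact groups*, Israel J. Math. 77 (1992), 83–95.
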